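\documentclass[10pt,letterpaper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Soliton resolution for the self-dual CSS]{Soliton resolution for the self-dual Chern-Simons-Schr\"odinger equation without symmetry}
\author{Claude}
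\date{Autonomous unpublished manuscript}
\keywords{Chern-Simons-Schr\"odinger equation, soliton resolution, blow-up, quantization, self-duality, multi-solitons}
\subjclass[2020]{35B40, 35B44, 35Q55}

\begin{abstract}
We study the self-dual Chern-Simons-Schr\"odinger equation on the plane, with no symmetry assumption and no restriction on the size of the data. We prove three results. First, every $H^1$ solution that blows up in finite time decomposes, continuously in time, into finitely many concentrating Jackiw-Pi vortices and an asymptotic profile. Each blow-up point carries a charge in $8\pi\mathbb{N}$, concentration is at least as fast as the pseudoconformal rate, and the asymptotic profile is in $H^1$ after an explicit singular gauge transformation. Second, every global solution with finite energy and variance is asymptotic to a sum of vortices with distinct velocities and a free wave. Third, we construct solutions of both kinds with any number of prescribed vortices of finite variance and with large radiation.

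Soliton resolution was previously known for this equation under equivariance. Our proof uses no linearization. We regard the energy as the Yang-Mills energy of an $SU(2)$ connection in two dimensions. This represents any finite energy function, however concentrated, by a holomorphic map into $\CC^2$ on discs whose radius depends only on the energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The self-dual Chern-Simons-Schr\"odinger equation is a planar cubic Schr\"odinger equation in which the wave function generates its own magnetic field. It is $L^2$-critical, it has the pseudoconformal symmetry, and its static solutions form an explicit family of vortices. Its large data dynamics has so far been described only within equivariant classes. The aim of this paper is to remove the symmetry assumption. We prove soliton resolution for finite-time blow-up solutions (Theorem \ref{thm:blowup}) and for global solutions of finite variance (Theorem \ref{thm:global}). We then show that any number of solitons can occur (Theorem \ref{thm:exist}). Our starting points are the work of K.~Kim and Kwon \cite{KK1} on pseudoconformal blow-up and the equivariant resolution theorem of K.~Kim, Kwon, and Oh \cite{KKO2}.

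The model was introduced by Jackiw and Pi \cite{JP} to describe nonrelativistic charged matter in the plane. The Chern-Simons coupling attaches a magnetic flux to each charge. As a result a concentrated piece of a solution is felt at every distance.

\subsection{Covariant formulation}

Let $\phi:\R^{1+2}\to\CC$ be a scalar field and $A_0,A_1,A_2$ be real potentials. Set $\D_\alpha=\partial_\alpha+iA_\alpha$ and $F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha$. At the self-dual coupling the system is
\begin{equation}\label{eq:cov}
\left\{\begin{aligned}
\D_t\phi&=i(\D_1^2+\D_2^2)\phi+i|\phi|^2\phi,\\
F_{01}&=-\Im(\overline\phi\D_2\phi),\quad F_{02}=\Im(\overline\phi\D_1\phi),\quad F_{12}=-\tfrac12|\phi|^2.
\end{aligned}\right.
\end{equation}
Its symmetries include gauge transformations, translations, Galilean boosts, the time reversal $\phi\mapsto\overline\phi(-t,x_1,-x_2)$, the $L^2$-scaling, and the \emph{pseudoconformal transformation}
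\begin{equation}\label{eq:pc}
[\cC\phi](t,x)\coloneqq\frac1{|t|}e^{i\frac{|x|^2}{4t}}\phi\Big(-\frac1t,\frac x{|t|}\Big),
\end{equation}
which is an involution.

\subsubsection*{Bogomol'nyi operator}
Let $\D_\pm\coloneqq\D_1\pm i\D_2$, so that $\D_+^*=-\D_-$. The constraint on $F_{12}$ gives
\begin{equation}\label{eq:factor}
\D_\mp\D_\pm=\D_1^2+\D_2^2\pm\tfrac12|\phi|^2.
\end{equation}
Writing $\D_x=(\D_1,\D_2)$, the conserved \emph{charge} and \emph{energy} are
\[
M[\phi]\coloneqq\int|\phi|^2,\qquad E[\phi]\coloneqq\int\Big(\frac12|\D_x\phi|^2-\frac14|\phi|^4\Big)=\frac12\int|\D_+\phi|^2.
\]

\subsection{Coulomb gauge}

We impose $\partial_1A_1+\partial_2A_2=0$. Points and vectors of $\R^2$ are identified with complex numbers. Thus $x=x_1+ix_2$, $A=A_1+iA_2$, $u\cdot v=\Re(\overline uv)$, and $u\wedge v=\Im(\overline uv)$. The Biot-Savart law reads
\begin{equation}\label{eq:BS}
A[\phi](x)=-\frac i{4\pi}\int\frac{x-y}{|x-y|^2}|\phi(y)|^2dy.
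\end{equation}
We use the \emph{self-dual current} $\jj=\jj[\phi]\coloneqq-i\overline\phi\D_+\phi$, whose components are
\[
\jj_1=\Im(\overline\phi\D_1\phi)+\tfrac12\partial_2|\phi|^2,\qquad\jj_2=\Im(\overline\phi\D_2\phi)-\tfrac12\partial_1|\phi|^2.
\]
Then $A_0=\Delta^{-1}\operatorname{curl}\Im(\overline\phi\D_x\phi)=\frac12|\phi|^2+V[\phi]$, where
\begin{equation}\label{eq:V}
V[\phi](x)\coloneqq\Delta^{-1}\operatorname{curl}\jj=\frac1{2\pi}\int\frac{(x-y)\wedge\jj(y)}{|x-y|^2}dy.
\end{equation}
By \eqref{eq:factor}, the system \eqref{eq:cov} becomes
\begin{equation}\label{eq:CSS}\tag{CSS}
i\partial_t\phi=H_\phi\phi,\qquad H_\phi\coloneqq\D_+^*\D_++V[\phi].
\end{equation}

The Cauchy problem was studied by Berg\'e-de Bouard-Saut \cite{BdBS}, Huh \cite{Huh}, Liu-Smith-Tataru \cite{LST}, and Lim \cite{Lim}. In particular \eqref{eq:CSS} is locally well-posed in $H^1$. Without symmetry, the known results on long time behavior include scattering for small localized data by Oh-Pusateri \cite{OP} and global existence below the threshold charge; see Ataei \cite{Ataei}.

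\subsection{Static solutions for the self-dual (CSS)}

For a holomorphic map $\Psi$ with values in $\CC^2$, define, away from its zeros,
\[
Q[\Psi]\coloneqq\sqrt8\,\frac{\det(\Psi,\Psi')}{|\Psi|^2}.
\]
For $U\in SU(2)$ and scalar holomorphic $u$, direct computation gives
\begin{equation}\label{eq:Qalg}
Q[U\Psi]=Q[\Psi],\qquad Q[u\Psi]=\frac{u^2}{|u|^2}Q[\Psi],\qquad\Delta\log|\Psi|^2=\tfrac12|Q[\Psi]|^2.
\end{equation}
For $N\geq1$, let $\cM_N$ be the set of \emph{Jackiw-Pi vortices of degree $N$}:
\[
Q[p,q]=\sqrt8\,\frac{pq'-qp'}{|p|^2+|q|^2},
\]
where $p$ and $q$ are polynomials without common zeros, $p$ is monic of degree $N$, and $\deg q<N$. This family has $4N$ real parameters. It is invariant under translations, phase rotations, and the $L^2$-scaling.

By \eqref{eq:Qalg}, each $Q\in\cM_N$ has $M[Q]=8\pi N$ and $\D_+Q=0$, so it is a static solution of \eqref{eq:CSS}. Ataei, Lundholm, and Nguyen \cite{ALN} proved that every nonzero $H^1$ function of zero energy belongs to some $\cM_N$. The $m$-equivariant soliton of \cite{KK1} is $Q[x^{m+1},-1]$.

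At infinity $|Q[p,q]|\sim|x|^{\deg q-N-1}$. Hence $Q[p,q]$ has \emph{finite variance}, meaning $|x|Q\in L^2$, exactly when $\deg q\leq N-2$. In that case $|Q|\lesssim(1+|x|)^{-3}$. Such vortices exist in every degree $N\geq2$, and they give the explicit finite energy blow-up solutions
\begin{equation}\label{eq:S}
S_Q(t,x)\coloneqq\frac1{|t|}Q\Big(\frac x{|t|}\Big)e^{i\frac{|x|^2}{4t}},\qquad t<0.
\end{equation}

\subsection{Soliton resolution and main results}

Our first result describes every finite-time singularity in the energy space.

\begin{thm}[Soliton resolution at finite time]\label{thm:blowup}
Let $T<\infty$ and let $\phi\in C([0,T);H^1)$ solve \eqref{eq:CSS}. Then there exist $J\geq0$, distinct points $a_1,\dots,a_J$, integers $N_j\geq1$, $L^2$-continuous curves $t\mapsto Q_j(t)\in\cM_{N_j}$ defined for $t$ near $T$, and $z^*\in L^2$ such that
\begin{equation}\label{eq:res}
\phi(t,x)-\sum_{j=1}^J\frac1{T-t}Q_j\Big(t,\frac{x-a_j}{T-t}\Big)\to z^*\qquad\text{in }L^2
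\end{equation}
as $t\to T^-$. The solution blows up at $T$ if and only if $J\geq1$. Moreover, the following hold.
\begin{itemize}
\item (Quantization of charge) In duality with bounded continuous functions,
\begin{equation}\label{eq:mu}
|\phi(t)|^2dx\rightharpoonup|z^*|^2dx+8\pi\sum_jN_j\delta_{a_j}.
\end{equation}
\item (Regularity of the asymptotic profile) With $\theta_j\coloneqq\arg(x-a_j)$,
\begin{equation}\label{eq:ztilde}
\widetilde z^*\coloneqq e^{-2i\sum_jN_j\theta_j}z^*\in H^1(\R^2).
\end{equation}
\item (Blow-up speed) For every $L>0$,
\begin{equation}\label{eq:speed}
\limsup_{t\to T^-}\sum_j\int\min\{|y|,L\}^2|Q_j(t,y)|^2dy\leq8\big(E[\phi]-E[\widetilde z^*]\big).
\end{equation}
If $J\geq1$, then $\liminf_{t\to T^-}(T-t)\|\D_x\phi(t)\|_{L^2}\geq2\pi E[\phi]^{-1/2}$.
\end{itemize}
\end{thm}

Let $H^{1,1}\coloneqq\{f\in H^1:|x|f\in L^2\}$. Together with Theorem \ref{thm:blowup}, the next result covers all solutions with data in this space.

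\begin{thm}[Soliton resolution for global solutions]\label{thm:global}
Let $\phi$ solve \eqref{eq:CSS} on $[0,\infty)$ with $\phi(0)\in H^{1,1}$. Then there exist $J\geq0$, distinct velocities $v_1,\dots,v_J$, integers $N_j\geq1$, $L^2$-continuous curves $t\mapsto Q_j(t)\in\cM_{N_j}$ defined for large $t$, and $\phi^+\in L^2$ such that
\begin{equation}\label{eq:resglobal}
\phi(t,x)-\sum_{j=1}^Je^{\frac i2v_j\cdot x-\frac i4|v_j|^2t}Q_j(t,x-v_jt)-e^{it\Delta}\phi^+\to0\qquad\text{in }L^2
\end{equation}
as $t\to\infty$. We have $M[\phi]=8\pi\sum_jN_j+\|\phi^+\|_{L^2}^2$, and for every $L>0$,
\begin{equation}\label{eq:size}
\limsup_{t\to\infty}\sum_j\int\min\{|y|,L\}^2|Q_j(t,y)|^2dy\leq\int|x|^2|\phi(0,x)|^2dx.
\end{equation}
\end{thm}

In the converse direction, the number of vortices, their locations, and their shapes can be prescribed.

\begin{thm}[Construction of multi-vortex solutions]\label{thm:exist}
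Let $a_1,\dots,a_J$ be distinct points, let $Q_j\in\cM_{N_j}$ have finite variance, and let $z^*\in C_c^\infty(\R^2\setminus\{a_1,\dots,a_J\})$. Then there exist $t_0<0$ and a solution $\phi\in C([t_0,0);H^{1,1})$ of \eqref{eq:CSS} with
\[
\phi(t,x)-\sum_{j=1}^JS_{Q_j}(t,x-a_j)\to z^*\qquad\text{in }L^2
\]
as $t\to0^-$. The forward global solution $\cC\phi$ satisfies \eqref{eq:resglobal} with $v_j=a_j$, $Q_j(t)\equiv Q_j$, and $\widehat{\phi^+}(\xi)=4\pi iz^*(2\xi)$.
\end{thm}

Theorem \ref{thm:blowup} also gives the analogue of Merle's rigidity theorem \cite{Merle93}, at every level of charge.

\begin{cor}\label{cor:rigid}
If $J=1$ and $z^*=0$ in Theorem \ref{thm:blowup}, then $\phi(t,x)=S_Q(t-T,x-a_1)$ for a vortex $Q$ of finite variance. In particular, $H^1$ solutions with the threshold charge $M[\phi]=8\pi$ are global, and those in $H^{1,1}$ scatter in $L^2$.
\end{cor}

\medskip
\emph{Comparison with earlier results.}
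\medskip

1. \emph{Equivariant \eqref{eq:CSS}.} Liu-Smith \cite{LiuSmith} proved scattering below the charge of the equivariant soliton. The threshold was studied by Li-Liu \cite{LiLiu} and Dodson \cite{Dodson}. Blow-up solutions were constructed in \cite{KK1,KK2,KKO1,KKO3}, and the blow-up rate of $H^3$ solutions with index $m\geq1$ was determined by K.~Kim \cite{Kim}. The closest result to ours is that of K.~Kim, Kwon, and Oh \cite{KKO2}. They proved soliton resolution for equivariant solutions, in $H^1$ at finite time and in $H^{1,1}$ at infinite time. In that setting at most one soliton appears and it does not move. Theorems \ref{thm:blowup} and \ref{thm:global} remove equivariance in the same function spaces. The possibility of spatially separated multi-solitons was raised in \cite{KKO2}, and Theorem \ref{thm:exist} confirms it.

2. \emph{Calogero-Moser derivative NLS.} For this one-dimensional self-dual equation, T.~Kim and Kwon \cite{TKK} proved soliton resolution without symmetry, again in $H^1$ and $H^{1,1}$. There the zero energy states form a single orbit of the symmetry group, and solitons are extracted one at a time using coercivity near that orbit. For \eqref{eq:CSS} the zero energy states form noncompact families of arbitrarily large dimension, and we proceed differently.

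3. \emph{$L^2$-critical NLS.} Merle and Rapha\"el \cite{MR} proved quantization of the blow-up mass near the ground state. For arbitrary $H^1$ data, a recent preprint of Zhang \cite{Zhang} obtains a limit measure with finitely many atoms, each of at least the ground state mass. It does not quantize the atoms or identify the profiles. Theorem \ref{thm:blowup} does both for \eqref{eq:CSS}. The NLS counterparts of Theorem \ref{thm:exist} are due to Merle \cite{Merle90} and Bourgain-Wang \cite{BW}.

\medskip
\emph{Comments on Theorems \ref{thm:blowup}-\ref{thm:exist}.}
\medskip

1. \emph{One vortex for each point.} All the charge that concentrates at $a_j$ is described by one exact static solution $Q_j(t)$, which may contain several bubbles. For example, $Q[x^2,x-\varepsilon]$ converges pointwise to $e^{2i\arg x}Q[x,1]$ on $x\neq0$ as $\varepsilon\to0$, and the remaining charge $8\pi$ concentrates at the origin. Thus there are bubble trees of zero energy. The energy argument that excludes them under equivariance \cite{KKO2} therefore does not extend to the general case.

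2. \emph{The singular gauge transformation.} For an $m$-equivariant soliton we have $N=m+1$, and \eqref{eq:ztilde} turns an $m$-equivariant function into a $-(m+2)$-equivariant one. This is the shift of index discovered in \cite{KK1}. By \eqref{eq:ztilde}, the flow can be restarted at time $T$ from $\widetilde z^*$. The energy does not increase and the charge drops by $8\pi\sum_jN_j$. After at most $M[\phi]/8\pi$ restarts one obtains a global evolution.

3. \emph{Sharpness of the bounds.} As $L\to\infty$, the solution $S_Q$ gives equality in \eqref{eq:speed}, and a static vortex of finite variance gives equality in \eqref{eq:size}. If $N_j=1$, then $Q_j(t)=Q[y-b(t),c(t)]$ has scale $|c(t)|$ and infinite variance. Both bounds then force $c(t)\to0$. So a vortex of degree one concentrates strictly faster than $T-t$ in Theorem \ref{thm:blowup}, and it collapses in infinite time in Theorem \ref{thm:global}.

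4. \emph{What remains open.} We do not prove that $Q_j(t)$ has a limit, and we do not decide whether bubble trees occur dynamically. As in \cite{KKO2,TKK}, the weight in Theorem \ref{thm:global} is needed to apply \eqref{eq:pc}. Theorem \ref{thm:exist} allows large $z^*$ in an $L^2$-dense class, but it does not treat every profile permitted by \eqref{eq:ztilde}.

\subsection{Strategy of the proof}\

1. \emph{Transport of charge.} The density $|\phi|^2$ is transported by $\jj$, and $|\jj|=|\phi||\D_+\phi|$. Its mean square velocity is therefore bounded by the conserved energy. So $|\phi(t)|^2$ has a limit $\mu$, and it is within distance $O(T-t)$ of that limit. Flux estimates of this kind go back to Banica \cite{Banica} for NLS at the critical mass. Self-duality makes them available at every charge.

2. \emph{Holomorphic representation.} This is the main step. Integrable vortex equations are known to express the flatness of a nonabelian connection; see Ross-Schroers \cite{RS} and Ross \cite{Ross}. We use this connection for \emph{arbitrary} $\phi\in H^1$. Its curvature is $\D_+\phi$, so $E[\phi]$ is a Yang-Mills energy, which is subcritical in two dimensions. A gauge transformation absorbs all the concentration of $\phi$. A complex gauge transformation then produces a holomorphic $\Psi$ with $\phi\approx Q[\Psi]$ on any disc of radius $\ll E^{-1/2}$. The constants do not depend on $\|\nabla\phi\|_{L^2}$.

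3. \emph{Quantization.} At the scale $\sqrt{T-t}$ around an atom of $\mu$ of mass $m$, the energy tends to zero and the density tends to $m\delta_0$. This forces $|\Psi|\to|x|^{m/8\pi}$, so $m/8\pi$ is an integer. Polynomial division replaces $\Psi$ by a pair $(p,q)$. The argument applies at all times near $T$ and needs no separate analysis of the regions between bubbles.

4. \emph{Backward construction.} For Theorem \ref{thm:exist} we follow the compactness scheme of \cite{Merle90}, with a Lyapunov/virial functional in the spirit of \cite{Martel,RSz,KK1}. Here the functional is a sum of squares. It is used only to bound the velocity of the charge, so no modulation parameters or spectral information are needed.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} contains the local theory and the basic estimates. In Section \ref{sec:hol}, we prove the holomorphic representation and quantization. In Section \ref{sec:res}, we prove Theorems \ref{thm:blowup} and \ref{thm:global} and Corollary \ref{cor:rigid}. In Section \ref{sec:construct}, we reduce Theorem \ref{thm:exist} to a bootstrap lemma, which is proved in Section \ref{sec:boot}.

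\section{Notations and preliminaries}\label{sec:prelim}

\subsection{Basic notations}

We write $\|\cdot\|$ for the $L^2(\R^2)$ norm and $B_r(a)$ for an open disc, with $B_r=B_r(0)$. The letter $C$ always denotes an absolute constant. The dependence of the constants in $\lesssim$ and $O(\cdot)$ is specified where it matters. For a finite measure $\mu$, we define $A[\mu]$ by \eqref{eq:BS} with $d\mu$ in place of $|\phi|^2dy$.

Let $\partial_\pm\coloneqq\partial_1\pm i\partial_2$. Holomorphic functions satisfy $\partial_+\Psi=0$ and $\partial_-\Psi=2\Psi'$. For $\phi\in H^1$, define the continuous function
\[
h[\phi](x)\coloneqq\frac1{4\pi}\int\log\frac{|x-y|}{\max\{1,|y|\}}\,|\phi(y)|^2dy.
\]
It satisfies
\begin{equation}\label{eq:h}
A=-i\partial_+h,\qquad\D_+=\partial_++\partial_+h,\qquad h(x)\leq\frac{M[\phi]}{4\pi}\log(1+|x|).
\end{equation}
The Hardy-Littlewood-Sobolev inequality and Plancherel's theorem give
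\begin{equation}\label{eq:HLS}
\|A\|_{L^4}\leq C\|\phi\|\|\phi\|_{L^4},\quad\|\nabla A\|\leq C\|\phi\|_{L^4}^2,\quad\|V\|_{L^4}\leq C\|\phi\|_{L^4}\|\D_+\phi\|.
\end{equation}
By \eqref{eq:factor}, for $f\in H^1$,
\begin{equation}\label{eq:bogo}
\|\D_xf\|^2=\|\D_+f\|^2+\frac12\int|\phi|^2|f|^2.
\end{equation}
Taking $f=\phi$ and using \eqref{eq:HLS}, we get
\begin{equation}\label{eq:H1}
\|\nabla\phi\|\leq C(1+\|\phi\|)\|\D_x\phi\|.
\end{equation}

\subsection{Local theory of (CSS)}

\begin{prop}[{$H^1$ Cauchy theory \cite{Huh}, \cite[Theorem 1.1]{Lim}}]\label{prop:LWP}
For each $D>0$ there is $\tau>0$ such that every $\phi_0$ with $\|\phi_0\|_{H^1}\leq D$ is the initial value of a unique solution $\phi\in C([-\tau,\tau];H^1)$ of \eqref{eq:CSS}. The solution map is continuous into this space, and two such solutions satisfy
\[
\sup_{|t|\leq\tau}\|\phi(t)-\widetilde\phi(t)\|\lesssim_D\|\phi_0-\widetilde\phi_0\|.
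\]
Higher Sobolev regularity persists, and $M$ and $E$ are conserved.
\end{prop}

The second identity in the next lemma is the covariant conjugation identity of \cite{KKO1}. We include its short proof.

\begin{lem}[Local identities]\label{lem:id}
Let $\phi$ be an $H^1$ solution. In the sense of distributions,
\begin{equation}\label{eq:cont}
\partial_t|\phi|^2+2\operatorname{div}\jj=0,\qquad i\partial_t\D_+\phi=H_\phi\D_+\phi.
\end{equation}
For $X\in C_c^\infty(\R^2;\CC)$,
\begin{equation}\label{eq:virial}
\frac d{dt}\int X\cdot\jj=\Re\int\overline{\D_+\phi}\,\big[(\partial_-X)\D_+\phi+(\partial_+X)\D_-\phi+(\Delta X)\phi\big].
\end{equation}
\end{lem}

\begin{proof}
By Proposition \ref{prop:LWP} and \eqref{eq:HLS}, we may assume that $\phi$ is smooth. The first identity is the usual continuity equation, because $\jj$ and $\Im(\overline\phi\D_x\phi)$ have the same divergence. Combining it with \eqref{eq:BS}, \eqref{eq:V}, and $\partial_-\jj=\operatorname{div}\jj+i\operatorname{curl}\jj$, we get
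\[
\partial_tA-\partial_+V=i\partial_+\Delta^{-1}\partial_-\jj=\overline\phi\D_+\phi.
\]
Hence $[\partial_t+iV,\D_+]=i\overline\phi\D_+\phi$. Applying $\D_+$ to $(\partial_t+iV)\phi=i\D_-\D_+\phi$ and using \eqref{eq:factor},
\[
(\partial_t+iV)\D_+\phi=i(\D_+\D_-+|\phi|^2)\D_+\phi=i\D_-\D_+\D_+\phi.
\]
This is the second identity. Finally, $\int X\cdot\jj=\Im\int\overline{X\phi}\,\D_+\phi$. Since $\phi$ and $\D_+\phi$ evolve by the same symmetric operator, the derivative of this quantity is $\Re\int\overline{[\D_-\D_+,X]\phi}\,\D_+\phi$. Expanding the commutator gives \eqref{eq:virial}.
\end{proof}

\subsection{Transport of charge}

\begin{lem}[Transport estimate]\label{lem:transport}
Let $\phi$ be an $H^1$ solution on $[t_1,t_2]$. Let $\kappa(t,x)\geq0$ be bounded and Lipschitz, and let $v(t,x)$ be a bounded vector field with $(\partial_t+v\cdot\nabla)\kappa\geq0$ almost everywhere. Then
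\begin{equation}\label{eq:transport}
\|(\kappa\phi)(t_1)\|-\|(\kappa\phi)(t_2)\|\leq2\int_{t_1}^{t_2}\big\||\nabla\kappa|(\D_+-\tfrac i2v)\phi\big\|dt.
\end{equation}
If $\kappa$ does not depend on time, then
\begin{equation}\label{eq:transport0}
\big|\|\kappa\phi(t_1)\|-\|\kappa\phi(t_2)\|\big|\leq2\int_{t_1}^{t_2}\big\||\nabla\kappa|\D_+\phi\big\|dt\leq\sqrt{8E}\,\|\nabla\kappa\|_{L^\infty}(t_2-t_1).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:cont} and mollification of $\kappa$, for almost every $t$,
\[
\frac d{dt}\|\kappa\phi\|^2=2\int\kappa(\partial_t\kappa+v\cdot\nabla\kappa)|\phi|^2+4\int\kappa\nabla\kappa\cdot\big(-i\overline\phi(\D_+-\tfrac i2v)\phi\big).
\]
The first term is nonnegative, and it vanishes when $v=0$ and $\partial_t\kappa=0$. Apply the Cauchy-Schwarz inequality to the second term and integrate.
\end{proof}

Take $\kappa=\min\{(|x|-L)_+,L'\}$ in \eqref{eq:transport0} and let $L'\to\infty$. For $H^{1,1}$ data this bounds $\||x|\phi(t)\|$ and shows that $\|(|x|-L)_+\phi(t)\|\to0$ as $L\to\infty$, locally uniformly in $t$. Hence such solutions are continuous in $H^{1,1}$, and so is $u=\cC\phi$ for $t\neq0$. From \eqref{eq:BS} and \eqref{eq:V},
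\begin{equation}\label{eq:pcfields}
A[u]=\frac{A[\phi]}{|t|},\qquad\jj[u]=\frac{\jj[\phi]}{|t|^3}+\frac x{2t}|u|^2,\qquad V[u]=\frac{V[\phi]}{t^2}-\frac{x\cdot A[u]}t,
\end{equation}
where the fields of $\phi$ are evaluated at $(-1/t,x/|t|)$. Substitution shows that $u$ solves \eqref{eq:CSS}. Its energy is
\begin{equation}\label{eq:pcenergy}
E[\cC\phi]=\tfrac18\|(x+2is\D_+)\phi(s)\|^2,\qquad s=-1/t.
\end{equation}

\subsection{Regions of small charge}

\begin{lem}[Small charge regularity]\label{lem:small}
There is an absolute constant $\epsilon_0>0$ with the following properties.
\begin{enumerate}
\item If $\phi\in H^1$, $\kappa$ is real, bounded, and Lipschitz, and $\int_{\{\kappa\neq0\}}|\phi|^2\leq\epsilon_0$, then
\[
\|\kappa\D_x\phi\|\leq C\|\kappa\D_+\phi\|+C\|\phi\nabla\kappa\|.
\]
\item Let $\phi$ be a solution with $\int_{B_{4r}(a)}|\phi(t)|^2\leq\epsilon_0$ on some time interval, and let $\eta\in C_c^\infty(B_r(a))$. On that interval,
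\[
\|\phi\|_{H^1(B_r(a))}+\|A\|_{L^\infty(B_r(a))}\lesssim1,\qquad\Big|\frac d{dt}\int\phi\overline\eta\Big|+\Big|\frac d{dt}\int\D_+\phi\,\overline\eta\Big|\lesssim_\eta1.
\]
The constants depend on $r$ and on upper bounds for $M$ and $E$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq:bogo} with $f=\kappa\phi$,
\[
\|\kappa\D_x\phi\|\leq\|\kappa\D_+\phi\|+2\|\phi\nabla\kappa\|+\|\kappa|\phi|^2\|.
\]
The Sobolev inequality and the diamagnetic inequality $|\nabla|\phi||\leq|\D_x\phi|$ give
\[
\|\kappa|\phi|^2\|\leq C\|\nabla(\kappa|\phi|^2)\|_{L^1}\leq C\epsilon_0^{1/2}\big(\|\kappa\D_x\phi\|+\|\phi\nabla\kappa\|\big).
\]
For small $\epsilon_0$ the first term is absorbed.

(2) By (1), $|\phi|$ is bounded in $H^1(B_{2r}(a))$, hence in $L^8(B_{2r}(a))$. On this disc $|\phi|^2$ is therefore bounded in $L^4$ and $\jj$ is bounded in $L^{4/3}$. On $\R^2$ both are bounded in $L^1$. Splitting the integrals \eqref{eq:BS} and \eqref{eq:V} at $\partial B_{2r}(a)$, we bound $A$ in $L^\infty(B_r(a))$ and $V$ in $L^4(B_r(a))$. With (1), this gives the $H^1$ bound. It also bounds
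\[
H_\phi\eta=-\Delta\eta-2i(A_1\partial_1+A_2\partial_2)\eta+\big(|A|^2-\tfrac12|\phi|^2+V\big)\eta
\]
in $L^2$. The remaining estimates follow from \eqref{eq:CSS} and \eqref{eq:cont}.
\end{proof}

\section{Holomorphic structure of finite energy functions}\label{sec:hol}

This section does not use the evolution equation. Let $\Omega\coloneqq(-2,2)^2$.

\subsection{The $SU(2)$ connection}

Given $\phi$ and $A=A[\phi]$, set $c=\phi/\sqrt8$ and define the $\mathfrak{su}(2)$-valued functions
\[
\omega_1\coloneqq\begin{pmatrix}-\frac i2A_1&-\overline c\\c&\frac i2A_1\end{pmatrix},\qquad
\omega_2\coloneqq\begin{pmatrix}-\frac i2A_2&i\overline c\\ic&\frac i2A_2\end{pmatrix}.
\]
Let $\cF\coloneqq\partial_1\omega_2-\partial_2\omega_1+[\omega_1,\omega_2]$ be the curvature. Its upper left entry is $-\frac i2F_{12}-2i|c|^2$, which vanishes by the Chern-Simons constraint. Its lower left entry is $i\D_1c-\D_2c$. Thus
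\begin{equation}\label{eq:curv}
\cF=\frac i{\sqrt8}\begin{pmatrix}0&\overline{\D_+\phi}\\\D_+\phi&0\end{pmatrix}.
\end{equation}
With $\mathbf e_1=(1,0)^{\mathsf T}$, we also have by \eqref{eq:h}
\begin{equation}\label{eq:columns}
(\omega_1+i\omega_2)\mathbf e_1=-\tfrac12(\partial_+h)\mathbf e_1,\qquad\det\big(\mathbf e_1,(\omega_1-i\omega_2)\mathbf e_1\big)=\frac\phi{\sqrt2}.
\end{equation}

\subsection{Holomorphic representation}

\begin{prop}[Holomorphic representation]\label{prop:hol}
There is an absolute constant $\delta_0>0$ with the following property. If $\phi\in H^1(\R^2)$ and $\delta\coloneqq\|\D_+\phi\|_{L^2(\Omega)}<\delta_0$, then there exist a holomorphic map $\Psi:\Omega\to\CC^2\setminus\{0\}$ and a function $\mathcal R\geq0$ such that
\begin{gather}
\big|h[\phi]-\log|\Psi|^2\big|\leq C\delta\quad\text{on }\Omega,\label{eq:hol1}\\
|\phi-Q[\Psi]|\leq C\delta|Q[\Psi]|+\mathcal R\quad\text{on }B_1,\qquad\|\mathcal R\|_{L^8(B_1)}\leq C\delta.\label{eq:hol2}
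\end{gather}
The map $\phi\mapsto\Psi$ is continuous from $H^1$ to $C(\overline\Omega)$.
\end{prop}

\begin{proof}
In Steps 1--3 we assume $\phi\in C_c^\infty(\R^2)$.

\emph{Step 1: Axial gauge.} Define $g:\overline\Omega\to SU(2)$ by the ordinary differential equations
\[
g(0)=I,\qquad\partial_2g=g\omega_2\ \text{ on }\{x_1=0\},\qquad\partial_1g=g\omega_1\ \text{ on }\overline\Omega.
\]
Set $\alpha\coloneqq g\omega_2g^{-1}-(\partial_2g)g^{-1}$. Then
\begin{equation}\label{eq:axial}
(\partial_\pm\pm i\alpha)g=g(\omega_1\pm i\omega_2),\qquad\partial_1\alpha=g\cF g^{-1},\qquad\alpha|_{x_1=0}=0.
\end{equation}
Since $g$ is unitary, \eqref{eq:curv} gives
\begin{equation}\label{eq:beta}
|\alpha(x)|\leq\beta(x_2)\coloneqq\int_{-2}^2|\cF(s,x_2)|ds,\qquad\|\beta\|_{L^2(-2,2)}\leq C\delta.
\end{equation}

\emph{Step 2: Complex gauge.} Let $\mathcal Tf(x)\coloneqq\frac1{2\pi}\int_\Omega\frac{f(y)}{x-y}dy$ be the Cauchy transform, so that $\partial_+\mathcal Tf=f$ on $\Omega$. For $x\in\overline\Omega$, we have by \eqref{eq:beta}
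\begin{equation}\label{eq:cauchy}
\int_\Omega\frac{|\alpha(y)|}{|x-y|}dy\leq C\int_{-2}^2\beta(y_2)\big(1+\big|\log|x_2-y_2|\big|\big)dy_2\leq C\delta.
\end{equation}
If $\delta_0$ is small, a Neumann series gives a continuous matrix-valued solution of $G=I-i\mathcal T(\alpha G)$. It is smooth in $\Omega$ by elliptic regularity, and
\begin{equation}\label{eq:G}
(\partial_++i\alpha)G=0,\qquad\|G-I\|_{L^\infty(\Omega)}+\|\partial_-G\|_{L^2(\Omega)}\leq C\delta\leq\tfrac12.
\end{equation}
Here we used that $\partial_-\mathcal T$ is bounded on $L^2$.

Set $\Gamma\coloneqq G^{-1}(\partial_-G-i\alpha G)$. As operators,
\begin{equation}\label{eq:conj}
G^{-1}(\partial_++i\alpha)G=\partial_+,\qquad G^{-1}(\partial_--i\alpha)G=\partial_-+\Gamma.
\end{equation}
Taking the commutator of these two operators, we get $\partial_+\Gamma=-2iG^{-1}(\partial_1\alpha)G$. By \eqref{eq:axial}, \eqref{eq:beta}, and \eqref{eq:G},
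\[
\|\Gamma\|_{L^2(\Omega)}+\|\partial_+\Gamma\|_{L^2(\Omega)}\leq C\delta.
\]
We apply the identity $\|\nabla f\|=\|\partial_+f\|$ to a cutoff of $\Gamma$ and use the Sobolev embedding. This gives
\begin{equation}\label{eq:Gamma}
\|\Gamma\|_{L^8(B_1)}\leq C\delta.
\end{equation}

\emph{Step 3: The holomorphic map.} Let $\sigma\coloneqq e^{h/2}g\mathbf e_1$. By \eqref{eq:axial}, \eqref{eq:columns}, and $\det g=1$,
\[
|\sigma|^2=e^h,\qquad(\partial_++i\alpha)\sigma=0,\qquad\det\big(\sigma,(\partial_--i\alpha)\sigma\big)=\frac{e^h\phi}{\sqrt2}.
\]
Define $\Psi\coloneqq G^{-1}\sigma$. The first identity and \eqref{eq:G} give \eqref{eq:hol1}. By \eqref{eq:conj}, the second identity says that $\Psi$ is holomorphic, and the third one becomes
\[
\phi=\det G\,\frac{|\Psi|^2}{|G\Psi|^2}\Big(Q[\Psi]+\sqrt2\,\frac{\det(\Psi,\Gamma\Psi)}{|\Psi|^2}\Big).
\]
The factor in front is $1+O(\delta)$ by \eqref{eq:G}. Thus \eqref{eq:hol2} holds with $\mathcal R=C|\Gamma|$, by \eqref{eq:Gamma}.

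\emph{Step 4: Continuity.} We check that $\phi\mapsto\Psi$ is Lipschitz on $H^1$-bounded subsets of $\{\phi\in C_c^\infty:\delta<\delta_0\}$. This holds for $\omega_k\in H^1(\Omega)$, $\cF\in L^2(\Omega)$, and $h\in C(\overline\Omega)$, by \eqref{eq:HLS} and the definition of $h$. The $H^1(\Omega)$ norm controls the $L^1$ norm on every horizontal and vertical segment. Since $g$ is unitary, its defining equations show that it is a Lipschitz function of $\phi$ with values in $C(\overline\Omega)$. By \eqref{eq:axial}, the same is true of $\alpha\in L^2_{x_2}L^\infty_{x_1}$. By \eqref{eq:cauchy}, it is true of $G$ and $\Psi$ in $C(\overline\Omega)$.

The map therefore extends continuously to $\{\phi\in H^1:\delta<\delta_0\}$. Holomorphy and \eqref{eq:hol1} pass to the limit. So does \eqref{eq:hol2}, by Fatou's lemma applied to $(|\phi-Q[\Psi]|-C\delta|Q[\Psi]|)_+$.
\end{proof}

We will use the proposition together with an elementary observation:
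\begin{equation}\label{eq:kernel}
y\mapsto\log\frac{|\cdot-y|}{\max\{1,|y|\}}\in L^1(\Omega)\quad\text{is continuous and tends to $0$ as }|y|\to\infty.
\end{equation}

\subsection{Quantization and extraction of a vortex}

\begin{prop}[Quantization]\label{prop:quant}
Let $f\in C([t_1,T);H^1)$ be bounded in $L^2$, and let $m>0$. Assume that, as $t\to T^-$,
\[
E[f(t)]\to0\qquad\text{and}\qquad\int_{B_L}|f(t)|^2\to m\quad\text{for every }L>0.
\]
Then $m=8\pi N$ for an integer $N\geq1$. Moreover, there is an $L^2$-continuous curve $t\mapsto P(t)\in\cM_N$, defined for $t$ near $T$, with
\[
\|\mathbf 1_{B_1}f(t)-P(t)\|\to0.
\]
\end{prop}

\begin{proof}
For $t$ near $T$, let $\Psi_t$ be the map associated with $f(t)$ by Proposition \ref{prop:hol}.

\emph{Step 1: The limit of $\Psi_t$.} The charge of $f(t)$ on any fixed annulus centered at $0$ tends to zero. By \eqref{eq:kernel} and \eqref{eq:hol1},
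\[
\log|\Psi_t|^2\to\frac m{4\pi}\log|x|\qquad\text{in }L^1(\Omega).
\]
By \eqref{eq:h} and \eqref{eq:hol1}, the maps $\Psi_t$ are uniformly bounded on $\Omega$, so they form a normal family. Every limit point $\Psi_*$ as $t\to T$ satisfies $|\Psi_*|=|x|^{m/8\pi}$. Hence $N\coloneqq m/8\pi$ is the order of vanishing of $\Psi_*$ at $0$, and it is a positive integer. The holomorphic map $x^{-N}\Psi_*$ has modulus one. It is constant, because $\Delta|\Phi|^2=4|\Phi'|^2$ for holomorphic $\Phi$.

Set $v_t\coloneqq\Psi_t^{(N)}(0)/N!$. We have shown that $|v_t|\to1$ and that $\Psi_t-x^Nv_t\to0$ locally uniformly. There is a unique $U_t\in SU(2)$ with $U_tv_t=|v_t|\mathbf e_1$, and it is continuous in $t$. We replace $\Psi_t$ by $U_t\Psi_t$, which does not change $Q[\Psi_t]$. Then
\[
\Psi_t=(\psi_1,\psi_2)\to(x^N,0)\qquad\text{locally uniformly on }\Omega.
\]

\emph{Step 2: Division.} By Rouch\'e's theorem, for $t$ near $T$ the function $\psi_1$ has exactly $N$ zeros in $\overline{B_{3/2}}$, and they tend to $0$. Let $p$ be the monic polynomial with these zeros and let $u\coloneqq\psi_1/p$. By the maximum principle, $u\to1$ uniformly on $B_{3/2}$. Separating the principal parts of $\psi_2/\psi_1$, we write on $B_{3/2}$
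\[
\frac{\psi_2}{\psi_1}=\frac qp+k,\qquad\deg q<N,\qquad k(x)=\frac1{2\pi i}\oint_{|y|=3/2}\frac{\psi_2(y)}{\psi_1(y)}\frac{dy}{y-x}.
\]
Then $k,k'\to0$ uniformly on $B_1$, and $\Psi_t=u\cdot(p,q+kp)$. Since $\Psi_t$ has no zeros, $p$ and $q$ have no common zeros. Thus $P(t)\coloneqq Q[p,q]\in\cM_N$.

The coefficients of $p$ and $q$ are continuous in $t$. So $P(t)$ is pointwise continuous in $t$, and its norm is constant. Hence it is continuous in $L^2$.

\emph{Step 3: Comparison.} By \eqref{eq:Qalg},
\[
Q[\Psi_t]=\frac{u^2}{|u|^2}\sqrt8\,\frac{pq'-qp'+k'p^2}{|p|^2+|q+kp|^2}.
\]
On $B_1$ the denominator equals $(1+o(1))(|p|^2+|q|^2)$ uniformly. Hence
\[
|Q[\Psi_t]-P(t)|\leq o(1)(|P(t)|+1)\qquad\text{on }B_1.
\]
With \eqref{eq:hol2} and $\|P(t)\|^2=8\pi N$, this gives $\|f(t)-P(t)\|_{L^2(B_1)}\to0$. In particular $\int_{B_1}|P(t)|^2\to m=\|P(t)\|^2$, so $P(t)\to0$ in $L^2(\R^2\setminus B_1)$.
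\end{proof}

\section{Soliton resolution}\label{sec:res}

In Sections \ref{sub:atoms}--\ref{sub:speed} we prove Theorem \ref{thm:blowup}. Let $\phi$ be as in that theorem, and write $E=E[\phi]$ and $R(t)\coloneqq\sqrt{T-t}$.

\subsection{The limit measure and its atoms}\label{sub:atoms}

We have $\|\jj\|_{L^1}\leq\sqrt{2ME}$. By \eqref{eq:cont}, the function $t\mapsto\int\kappa|\phi(t)|^2$ is Lipschitz for every bounded Lipschitz $\kappa$. By \eqref{eq:transport0} with $\kappa=\min\{1,(|x|/L-1)_+\}$, the measures $|\phi(t)|^2dx$, $0\leq t<T$, are tight. They therefore converge as $t\to T$, in duality with bounded continuous functions, to a measure $\mu$ of total mass $M[\phi]$. Letting $t_2\to T$ in \eqref{eq:transport0}, we get
\begin{equation}\label{eq:tomu}
\big|\|\kappa\phi(t)\|-\|\kappa\|_{L^2(\mu)}\big|\leq2\int_t^T\big\||\nabla\kappa|\D_+\phi\big\|ds\leq\sqrt{8E}\,\|\nabla\kappa\|_{L^\infty}(T-t).
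\end{equation}

Let $a$ be an atom of $\mu$ and let $L>0$. Apply \eqref{eq:tomu} to a cutoff $\kappa$ with
\[
\mathbf 1_{B_{LR(t)}(a)}\leq\kappa\leq\mathbf 1_{B_{2LR(t)}(a)},\qquad|\nabla\kappa|\leq\frac1{LR(t)}.
\]
The right-hand side tends to zero, and $\|\kappa\|_{L^2(\mu)}^2\to\mu(\{a\})$. Using this for $L$ and for $L/2$, we obtain
\begin{equation}\label{eq:ball}
\int_{B_{LR(t)}(a)}|\phi(t)|^2\to\mu(\{a\})\qquad\text{for every }L>0.
\end{equation}
The rescaled function $f(t,y)\coloneqq R(t)\phi(t,a+R(t)y)$ has energy $(T-t)E\to0$. By \eqref{eq:ball}, Proposition \ref{prop:quant} applies to it.

Thus every atom has mass in $8\pi\mathbb N$, and the set of atoms is a finite set $\Sigma=\{a_1,\dots,a_J\}$. Write $\mu(\{a_j\})=8\pi N_j$. Let $P_j(t)$ be the curve given by Proposition \ref{prop:quant}, and define $Q_j(t,y)\coloneqq R(t)P_j(t,R(t)y)$. Then $Q_j(t)\in\cM_{N_j}$ and
\begin{equation}\label{eq:inner}
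\Big\|\mathbf 1_{B_{R(t)}(a_j)}\phi(t)-\frac1{T-t}Q_j\Big(t,\frac{\cdot-a_j}{T-t}\Big)\Big\|\to0.
\end{equation}

\subsection{Existence of the asymptotic profile}

Let $a\notin\Sigma$, and choose $r>0$ with $\mu(\overline{B_{4r}(a)})<\epsilon_0$. Lemma \ref{lem:small}(2) applies for $t$ near $T$. So $\phi(t)$ is bounded in $H^1(B_r(a))$ and has a limit in the sense of distributions on this disc. By Rellich's theorem it converges in $L^2(B_r(a))$. This defines $z^*\in L^2(\R^2)$ with
\[
\phi(t)\to z^*\qquad\text{in }L^2_{\mathrm{loc}}(\R^2\setminus\Sigma).
\]
Consequently $\mu=|z^*|^2dx$ outside $\Sigma$, which proves \eqref{eq:mu}.

The restriction of $\phi(t)$ to the complement of $\bigcup_jB_{R(t)}(a_j)$ converges weakly to $z^*$. By \eqref{eq:ball}, its squared norm tends to $M[\phi]-8\pi\sum_jN_j=\|z^*\|^2$. The convergence is therefore strong. Together with \eqref{eq:inner}, this proves \eqref{eq:res}.

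If $J=0$, the plane is covered by finitely many discs as above and an exterior region of small charge. By Lemma \ref{lem:small}(1) and \eqref{eq:H1}, $\phi(t)$ is bounded in $H^1$, so it extends beyond $T$. If $J\geq1$, then $\mu$ has an atom, and $\phi$ has no such extension.

\subsection{Regularity of the asymptotic profile}

We first claim that $z^*\in L^8(\R^2)$. By tightness and Lemma \ref{lem:small}(1), $|\phi(t)|$ is bounded in $H^1$ outside a large disc. It thus suffices to prove the claim near an arbitrary point $a$, which may be an atom.

Fix $r>0$ with $r\sqrt{2E}<\delta_0$, and apply Proposition \ref{prop:hol} to $f(t,y)=r\phi(t,a+ry)$. By \eqref{eq:h}, \eqref{eq:hol1}, and \eqref{eq:kernel}, the resulting maps $\Psi_t$ are uniformly bounded, and $\log|\Psi_t|$ is bounded in $L^1(\Omega)$. Along some sequence $t_n\to T$ they converge locally uniformly to a holomorphic map $\Psi_*\not\equiv0$. This map has finitely many zeros in $\overline{B_1}$, and $Q[\Psi_{t_n}]\to Q[\Psi_*]$ away from them. Factoring out these zeros and using \eqref{eq:Qalg}, we see that $Q[\Psi_*]$ is bounded on $B_1$. By \eqref{eq:hol2}, the functions $(|f(t_n)|-C|Q[\Psi_{t_n}]|)_+$ are bounded in $L^8(B_1)$. Fatou's lemma, along a subsequence converging almost everywhere, gives $z^*\in L^8(B_r(a))$. This proves the claim. In particular, $A[\widetilde z^*]=A[z^*]\in L^\infty$.

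By \eqref{eq:mu}, $A[\phi(t)]$ converges in the sense of distributions to
\[
A[\mu]=A[z^*]-2\sum_jN_j\nabla\theta_j.
\]
By Lemma \ref{lem:small}(2), it is locally uniformly bounded outside $\Sigma$. Hence, in the sense of distributions on $\R^2\setminus\Sigma$,
\begin{equation}\label{eq:weakD}
\D_+\phi(t)\to(\partial_++iA[\mu])z^*=e^{2i\sum_jN_j\theta_j}(\partial_++iA[\widetilde z^*])\widetilde z^*.
\end{equation}
The left-hand side is bounded in $L^2$. So the limit is in $L^2$, and the convergence is weak in $L^2(\R^2)$.

It follows that $\partial_+\widetilde z^*$ agrees with an $L^2$ function outside $\Sigma$. It has no part supported on $\Sigma$. Indeed, cutting a test function off at distance $\varepsilon$ from $a_j$ produces an error
\[
O\Big(\varepsilon^{-1}\int_{B_\varepsilon(a_j)}|z^*|\Big)=O\big(\|z^*\|_{L^2(B_\varepsilon(a_j))}\big)\to0.
\]
Thus $\widetilde z^*$ and $\partial_+\widetilde z^*$ belong to $L^2(\R^2)$, and \eqref{eq:ztilde} follows from Plancherel's theorem.

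\subsection{Blow-up speed}\label{sub:speed}

Let $U_r\coloneqq\bigcup_jB_r(a_j)$. By \eqref{eq:weakD}, weak lower semicontinuity on $\R^2\setminus U_r$, and conservation of energy,
\begin{equation}\label{eq:defect}
\lim_{r\to0}\limsup_{s\to T}\|\D_+\phi(s)\|_{L^2(U_r)}^2\leq2E-2E[\widetilde z^*].
\end{equation}
Fix $L>0$. For $t$ near $T$, we apply \eqref{eq:tomu} with
\[
\kappa(x)=\sum_j\min\big\{|x-a_j|,\ L(T-t),\ (2R(t)-|x-a_j|)_+\big\}.
\]
This function vanishes on $\Sigma$, so $\|\kappa\|_{L^2(\mu)}\leq L(T-t)\|z^*\|_{L^2(U_{2R(t)})}=o(T-t)$. Also $|\nabla\kappa|\leq\mathbf 1_{U_{2R(t)}}$. By \eqref{eq:defect},
\[
\limsup_{t\to T}\frac{\|\kappa\phi(t)\|^2}{(T-t)^2}\leq8\big(E-E[\widetilde z^*]\big).
\]
On $B_{R(t)}(a_j)$ we have $\kappa/(T-t)=\min\{|y|,L\}$ with $y=(x-a_j)/(T-t)$. Thus \eqref{eq:inner} gives \eqref{eq:speed}.

Suppose $J\geq1$. Then $E>0$, since solutions of zero energy are static. Take $L^2=2E/\pi$. By \eqref{eq:speed} and \eqref{eq:inner}, the disc $B_{L(T-t)}(a_1)$ carries a charge of at least $4\pi-o(1)$. By \eqref{eq:bogo} and the Cauchy-Schwarz inequality,
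\[
\|\D_x\phi(t)\|^2\geq\frac12\|\phi(t)\|_{L^4}^4\geq\frac{(4\pi)^2-o(1)}{2\pi L^2(T-t)^2}=\frac{4\pi^2-o(1)}{E(T-t)^2}.
\]
This completes the proof of Theorem \ref{thm:blowup}.\qed

\subsection{Global solutions and rigidity}

\begin{proof}[Proof of Theorem \ref{thm:global}]
The function $u=\cC\phi$ is an $H^1$ solution on $(-\infty,0)$. Letting $s\to0$ in \eqref{eq:pcenergy} gives $8E[u]=\||x|\phi(0)\|^2$. Apply Theorem \ref{thm:blowup} to $u$ on $[-1,0)$, and denote the resulting points, curves, and profile by $v_j$, $\widetilde Q_j$, and $z^*$. Set $Q_j(t)\coloneqq\widetilde Q_j(-1/t)$. Then \eqref{eq:size} follows from \eqref{eq:speed}. Since $\phi=\cC u$, the decomposition \eqref{eq:res} becomes
\[
\phi(t,x)=e^{i\frac{|x|^2}{4t}}\sum_jQ_j(t,x-v_jt)+\frac1te^{i\frac{|x|^2}{4t}}z^*\Big(\frac xt\Big)+o_{L^2}(1).
\]
In the $j$-th term we write
\[
\frac{|x|^2}{4t}=\frac{v_j\cdot x}2-\frac{|v_j|^2t}4+\frac{|x-v_jt|^2}{4t}.
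\]
By \eqref{eq:size}, $\limsup_{t\to\infty}\int_{|y|>L}|Q_j(t)|^2=O(L^{-2})$. Hence $\|(e^{i|y|^2/4t}-1)Q_j(t)\|\to0$, and the last phase may be dropped.

Define $\phi^+$ by $\widehat{\phi^+}(\xi)=4\pi iz^*(2\xi)$, where $\widehat f(\xi)=\int e^{-ix\cdot\xi}f$. Then $\|\phi^+\|=\|z^*\|$. The standard asymptotic formula
\[
e^{it\Delta}\phi^+=\frac1{4\pi it}e^{i\frac{|x|^2}{4t}}\widehat{\phi^+}\Big(\frac x{2t}\Big)+o_{L^2}(1)
\]
now gives \eqref{eq:resglobal}. The charge identity follows from \eqref{eq:mu}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
After translations, $T=0$ and $\mu=M[\phi]\delta_0$. Take $\kappa=\min\{|x|,L\}$ in \eqref{eq:tomu} and let $L\to\infty$. This gives $W(t)\coloneqq\||x|\phi(t)\|^2\leq8Et^2$, so $\phi$ is an $H^{1,1}$ solution. Applying \eqref{eq:cont} and \eqref{eq:virial} with cutoffs of $|x|^2$ and $x$, and removing the cutoffs, we get $W'=4\int x\cdot\jj$ and $W''=16E$. Hence $W=8Et^2$, and
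\[
\|(x+2it\D_+)\phi(t)\|^2=W-tW'+8Et^2=0.
\]
By \eqref{eq:pcenergy}, $\cC\phi$ has zero energy, so it is static. By \cite{ALN}, it is a vortex $Q$, and $Q\in H^{1,1}$. Thus $\phi=S_Q$.

If $M[\phi]=8\pi$, blow-up would force $J=N_1=1$ and $z^*=0$. This is impossible, because $\cM_1$ contains no vortex of finite variance. For $H^{1,1}$ data, the same argument applied to $\cC\phi$ gives $J=0$ in Theorem \ref{thm:global}. Negative times follow by time reversal.
\end{proof}

\section{Construction of multi-vortex solutions}\label{sec:construct}

In this section we reduce Theorem \ref{thm:exist} to Lemma \ref{lem:boot}. Let $a_j$, $Q_j$, and $z^*$ be as in the theorem. Write $S_j(t,x)\coloneqq S_{Q_j}(t,x-a_j)$, let $\mu$ be the measure on the right-hand side of \eqref{eq:mu}, and set
\[
\zeta\coloneqq(\partial_++iA[\mu])z^*\in C_c^\infty(\R^2).
\]

\subsection{Setup}

Fix $R>0$ such that the discs $B_{8R}(a_j)$ are disjoint from each other and from $\supp z^*$. On $B_{8R}(a_j)$ we write $\xi\coloneqq x-a_j$. Sets and compactly supported functions described in terms of $\xi$ are understood on all these discs at once.

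Let $\epsilon>0$ be a small absolute constant, to be fixed in Section \ref{sub:close}. Using a logarithmic cutoff, choose $r\in(0,R/4)$ and a smooth function $0\leq\chi\leq1$ supported in $\{|\xi|\leq R\}$ such that
\begin{equation}\label{eq:chi}
\chi=1\ \text{ on }\{|\xi|\leq4r\},\qquad|\xi||\nabla\chi|\leq\epsilon.
\end{equation}
Define the transition regions
\[
\cN\coloneqq\{4r\leq|\xi|\leq R\},\qquad\cN'\coloneqq\{2r\leq|\xi|\leq2R\}.
\]
Let $t_n\coloneqq-1/n$. From now on, the constants in $\lesssim$ and $O(\cdot)$ may depend on $a_j,Q_j,z^*$ and the cutoffs, but not on $n$, $t$, or $t_0$. The time $t_0<0$ is chosen last, close to $0$, and $n$ is large.

Fix a smooth function $0\leq\varphi\leq1$ supported in $B_r$ and equal to $1$ near $0$, and let $\varphi_j=\varphi(\cdot-a_j)$. The field $A[z^*]+\sum_{k\neq j}A[\varphi_kS_k(t_n)]$ is smooth, curl-free, and $O(1)$ on $B_R(a_j)$. Write it there as $-\nabla\vartheta_j$ with $\vartheta_j(a_j)=0$, so that $|\vartheta_j|\lesssim|x-a_j|$. Let $\phi_n$ be the solution of \eqref{eq:CSS} with
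\[
\phi_n(t_n)=z^*+\sum_je^{i\vartheta_j}\varphi_jS_j(t_n).
\]
We follow $\phi_n$ backward in time and usually drop the index $n$.

Define the \emph{Lyapunov/virial functional}
\[
\cI(t)\coloneqq\int\chi\Big|\D_+\phi-\frac{i\xi}{2t}\phi\Big|^2+\int(1-\chi)|\D_+\phi-\zeta|^2.
\]
Since $\chi\zeta=0$, convexity gives
\begin{equation}\label{eq:err}
\|\mathcal E(t)\|^2\leq\cI(t),\qquad\text{where }\ \mathcal E\coloneqq\big(\D_+-\tfrac i2v\big)\phi-\zeta,\quad v\coloneqq\frac{\chi\xi}t.
\end{equation}

At the initial time, we claim that
\begin{equation}\label{eq:init}
\cI(t_n)\lesssim t_n^2,\qquad E[\phi_n]\lesssim1,\qquad M[\phi_n]\to\|z^*\|^2+8\pi\sum_jN_j.
\end{equation}
On the support of the data $\chi$ is $0$ or $1$, so $\cI(t_n)=\|\mathcal E(t_n)\|^2$. We have $(\partial_++iA[S_j])S_j=\frac{i(x-a_j)}{2t}S_j$. By the choice of $\vartheta_j$, on $B_r(a_j)$,
\[
\mathcal E(t_n)=e^{i\vartheta_j}\big[(\partial_+\varphi_j)S_j+i(A[\varphi_jS_j]-A[S_j])\varphi_jS_j\big].
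\]
This is $O(t_n^2)$ in $L^2$, because $|S_j|\lesssim t_n^2|x-a_j|^{-3}$. On $\supp z^*$ we have $\mathcal E(t_n)=i(A[\phi_n]-A[\mu])z^*$. This is $O(|t_n|)$, because $\int|x-a_j||S_j|^2\lesssim|t_n|$ and $\|\varphi_jS_j\|^2=8\pi N_j+O(t_n^4)$. This proves the first and the last claims. The energy bound follows from $\|v\phi_n(t_n)\|^2\leq\sum_j\||y|Q_j\|^2$.

\subsection{Estimates away from the vortices}

\begin{lem}\label{lem:ext}
There is $r_0>0$ such that the following holds if $|t_0|$ is small. For every $t\in[t_0,t_n]$ in the lifespan of $\phi_n$, each disc of radius $r_0$ centered outside $\{|\xi|<2r\}$ carries a charge of at most $\epsilon_0$, and
\begin{equation}\label{eq:ext}
\|\phi(t)\|_{L^2(\cN')}+\Big|\int(\phi(t)-z^*)\overline{z^*}\Big|+\Big|\int(\D_+\phi(t)-\zeta)\overline\zeta\Big|\lesssim|t|.
\end{equation}
\end{lem}

\begin{proof}
If $\kappa$ vanishes on $\{|\xi|\leq r\}$, then \eqref{eq:transport0} and \eqref{eq:init} give
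\[
\|\kappa\phi(t)\|\leq\|\kappa z^*\|+O(\|\nabla\kappa\|_{L^\infty}|t|).
\]
Take $\kappa$ to be a cutoff at scale $r_0\leq r/2$. Choosing first $r_0$ and then $|t_0|$ small, we get the statement on discs. Taking $\kappa=1$ on $\cN'$ with support in $\{r\leq|\xi|\leq4R\}$, we bound the first term of \eqref{eq:ext}. The other two terms are $O(|t_n|)$ at time $t_n$, by \eqref{eq:init}. Their time derivatives are $O(1)$, by Lemma \ref{lem:small}(2) and a partition of unity on $\supp z^*$.
\end{proof}

\subsection{Reduction of Theorem \ref{thm:exist} to the main bootstrap lemma}

\begin{lem}[Main bootstrap]\label{lem:boot}
Let $|t_0|$ be sufficiently small. Assume that $\phi_n$ exists on $[t_1,t_n]\subset[t_0,t_n]$ and that
\begin{equation}\label{eq:hyp}
\cI(t)\leq|t|^{1/2}\qquad\text{for all }t\in[t_1,t_n].
\end{equation}
Then $\cI(t)\leq\frac9{10}|t|^{1/2}$ for all $t\in[t_1,t_n]$.
\end{lem}

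\begin{proof}[Proof of Theorem \ref{thm:exist} assuming Lemma \ref{lem:boot}]
\emph{Step 1: Uniform bounds.} We show that \eqref{eq:hyp} implies
\begin{equation}\label{eq:unif}
\|\phi_n(t)\|_{H^1}\lesssim|t|^{-1}.
\end{equation}
Fix $c>0$ such that $\|Q_j\|_{L^2(B)}\leq\frac12\epsilon_0^{1/2}$ for all $j$ and all discs $B$ of radius $2c$. Fix $t\in[t_1,t_n]$ and $y_0$ with $|t||y_0|\leq2r$. Choose $\eta$ with $\mathbf 1_{B_c(y_0)}\leq\eta\leq\mathbf 1_{B_{2c}(y_0)}$ and $|\nabla\eta|\leq1/c$, and set
\[
\kappa(s,x)=\eta\Big(\frac{x-a_j}{|s|}\Big),\qquad s\in[t,t_n].
\]
For small $|t_0|$, this is supported in $\{|\xi|\leq4r\}$. There $v=\xi/s$ and $\zeta=0$, so $(\partial_s+v\cdot\nabla)\kappa=0$. By \eqref{eq:transport}, \eqref{eq:err}, and \eqref{eq:hyp},
\[
\|(\kappa\phi)(t)\|\leq\|\eta Q_j\|+\frac2c\int_t^{t_n}|s|^{-3/4}ds\leq\frac12\epsilon_0^{1/2}+\frac8c|t_0|^{1/4}\leq\epsilon_0^{1/2}.
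\]
Together with Lemma \ref{lem:ext}, this shows that every disc of radius $c|t|$ carries a charge of at most $\epsilon_0$. We sum the square of the estimate of Lemma \ref{lem:small}(1) over a covering by such discs with bounded overlap. This gives $\|\D_x\phi(t)\|^2\lesssim E+t^{-2}M$, and \eqref{eq:unif} follows from \eqref{eq:H1}.

By \eqref{eq:init}, Lemma \ref{lem:boot}, Proposition \ref{prop:LWP}, and a continuity argument, $\phi_n$ exists on $[t_0,t_n]$ and satisfies \eqref{eq:hyp} and \eqref{eq:unif} there.

\emph{Step 2: The inner profiles.} Fix $j$, and consider the solution
\[
w_n(s,y)\coloneqq\frac1se^{i\frac{|y|^2}{4s}}\phi_n\Big(-\frac1s,a_j+\frac ys\Big),\qquad\frac1{|t_0|}\leq s\leq n,
\]
of \eqref{eq:CSS}. Since $|\vartheta_j|\lesssim|x-a_j|$, we have $w_n(n)\to Q_j$ locally uniformly. Let $\eta\in C_c^\infty(\R^2)$, and let $s$ be so large that $\supp\eta\subset B_{2rs}$. We claim that
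\begin{equation}\label{eq:slow}
\Big|\frac d{ds}\int w_n\overline\eta\Big|=\Big|\int\D_+w_n\overline{\D_+\eta}+\int V[w_n]w_n\overline\eta\Big|\lesssim_\eta s^{-5/4},
\end{equation}
where $\D_+$ is taken with the potential $A[w_n]$.

By \eqref{eq:unif}, the Gagliardo-Nirenberg inequality, and \eqref{eq:HLS}, both $w_n$ and $A[w_n]$ are bounded in $L^4$. By scaling and \eqref{eq:hyp},
\[
\|\D_+w_n(s)\|_{L^2(B_{4rs})}\leq s^{-1}\cI(-1/s)^{1/2}\leq s^{-5/4}.
\]
This bounds the first integral in \eqref{eq:slow}.

For the second integral we split \eqref{eq:V}, with integration variable $y'$, at $|y'|=4rs$. Inside, $\jj[w_n]$ is $O(s^{-5/4})$ in $L^1$, so its contribution to $V[w_n]$ is $O_\eta(s^{-5/4})$ in $L^{4/3}(\supp\eta)$. Outside, $|y-y'|\geq2rs$ for $y\in\supp\eta$. By \eqref{eq:pcfields}, the current is the sum of a term that is $O(s^{-1})$ in $L^1$ and of $\frac{y'}{2s}|w_n|^2$. For the latter we use
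\[
|(y-y')\wedge y'|=|(y-y')\wedge y|\leq|y||y-y'|.
\]
Both outer terms thus contribute $O_\eta(s^{-2})$ to $V[w_n]$ on $\supp\eta$. This proves \eqref{eq:slow}. Integrating it from $s$ to $n$, we get
\begin{equation}\label{eq:innerlimit}
\limsup_{n\to\infty}\Big|\int(w_n(s)-Q_j)\overline\eta\Big|\lesssim_\eta s^{-1/4}.
\end{equation}

\emph{Step 3: Passage to the limit.} By \eqref{eq:unif} and \eqref{eq:transport0}, the sequence $\phi_n(t_0)$ is bounded in $H^{1,1}$. Along a subsequence it converges in $L^2$ to some $\phi_0\in H^{1,1}$. Let $\phi$ be the solution with $\phi(t_0)=\phi_0$. By the $L^2$ difference bound of Proposition \ref{prop:LWP} and \eqref{eq:unif}, we have $\phi_n(t)\to\phi(t)$ in $L^2$ for every $t\in[t_0,0)$ in the lifespan of $\phi$. So $\phi$ inherits \eqref{eq:unif}, and it exists on all of $[t_0,0)$.

Passing to the limit in \eqref{eq:ext} and \eqref{eq:innerlimit}, and approximating $Q_j$ in $L^2$ by test functions, we obtain as $t\to0^-$
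\[
\int\phi(t)\overline{z^*}\to\|z^*\|^2,\qquad\int\phi(t)\overline{S_j(t)}\to\|Q_j\|^2.
\]
Let $\Phi(t)\coloneqq z^*+\sum_jS_j(t)$. Its terms are asymptotically orthogonal, so $\|\Phi(t)\|^2\to M[\phi]$ by \eqref{eq:init}. We have just shown that $\int\phi(t)\overline{\Phi(t)}\to M[\phi]$ as well. Therefore $\|\phi(t)-\Phi(t)\|\to0$. The statement on $\cC\phi$ follows as in the proof of Theorem \ref{thm:global}.
\end{proof}

\section{Proof of bootstrap Lemma \ref{lem:boot}}\label{sec:boot}

We assume \eqref{eq:hyp} and let $t\in[t_1,t_n]$. Recall that $C$ denotes absolute constants. In particular, $C$ does not depend on $\epsilon$, $r$, or $R$.

\subsection{Estimates in the transition region}

We claim that for small $|t_0|$,
\begin{equation}\label{eq:neck}
\Big\|\frac\xi t\phi(t)\Big\|_{L^2(\cN)}+\|\D_x\phi(t)\|_{L^2(\cN)}\leq C|t|^{1/4}.
\end{equation}
For $s\in[t,t_n]$, consider the weight
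\[
\kappa(s,x)=\min\Big\{\Big(\frac{|\xi|}{|s|}-\frac r{|t|}\Big)_+,\ \frac{(4R-|\xi|)_+}{|s|}\Big\}.
\]
Since $s<0$ and $v=\chi\xi/s$, on $\{|\xi|\leq4R\}$ we have
\[
(\partial_s+v\cdot\nabla)\frac{|\xi|}{|s|}=\frac{(1-\chi)|\xi|}{s^2}\geq0,\qquad(\partial_s+v\cdot\nabla)\frac{4R-|\xi|}{|s|}=\frac{4R-(1-\chi)|\xi|}{s^2}\geq0.
\]
Thus \eqref{eq:transport} applies. Moreover $|\nabla\kappa|\leq|s|^{-1}$, and $\zeta=0$ on the support of $\kappa$. Using \eqref{eq:err}, \eqref{eq:hyp}, and $|Q_j|\lesssim|y|^{-3}$, we get
\[
\|(\kappa\phi)(t)\|\leq\Big(\sum_j\int_{|y|\geq r/|t|}|y|^2|Q_j|^2\Big)^{1/2}+2\int_t^{t_n}|s|^{-3/4}ds\leq O(|t|)+8|t|^{1/4}.
\]
On $\cN'$ we have $\kappa(t,x)\geq|\xi|/(2|t|)$. For small $|t_0|$, it follows that
\[
\Big\|\frac\xi t\phi\Big\|_{L^2(\cN')}\leq17|t|^{1/4},\qquad\|\D_+\phi\|_{L^2(\cN')}\leq\|\mathcal E\|+\frac12\Big\|\frac\xi t\phi\Big\|_{L^2(\cN')}\leq10|t|^{1/4}.
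\]
By \eqref{eq:ext}, $\|\phi\|_{L^2(\cN')}=O(|t|)$. We may thus apply Lemma \ref{lem:small}(1) with a cutoff that equals $1$ on $\cN$ and is supported in $\cN'$. This gives $\|\D_x\phi\|_{L^2(\cN)}\leq C|t|^{1/4}+O(|t|)$, and \eqref{eq:neck} follows.

\subsection{Lyapunov/virial functional}

Let $X\coloneqq\chi\xi$ and
\[
\cK(t)\coloneqq2E[\phi]-\|\zeta\|^2-\frac1t\int X\cdot\jj+\frac1{4t^2}\int\chi|\xi|^2|\phi|^2.
\]
Expanding the squares in $\cI$, and using $\chi\zeta=0$ and \eqref{eq:ext}, we find
\begin{equation}\label{eq:IK}
\cI=\cK-2\Re\int(\D_+\phi-\zeta)\overline\zeta=\cK+O(|t|).
\end{equation}
In the same way,
\begin{equation}\label{eq:excess}
\int(1-\chi)|\D_+\phi|^2-\|\zeta\|^2=\int(1-\chi)|\D_+\phi-\zeta|^2+O(|t|).
\end{equation}

By \eqref{eq:cont},
\[
\frac d{dt}\int\chi|\xi|^2|\phi|^2=4\int X\cdot\jj+2\int|\xi|^2\nabla\chi\cdot\jj.
\]
Since the energy is conserved, this gives
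\[
\frac d{dt}(t^2\cK)=2t\big(\|\D_+\phi\|^2-\|\zeta\|^2\big)-t\frac d{dt}\int X\cdot\jj+\frac12\int|\xi|^2\nabla\chi\cdot\jj.
\]
We now use \eqref{eq:virial}. Here $\partial_-X=2\chi+\xi\partial_-\chi$ and $\partial_+X=\xi\partial_+\chi$, while $\nabla\chi$ and $\Delta X$ are supported in $\cN$. By \eqref{eq:chi}, we obtain
\[
\frac d{dt}(t^2\cK)=2t\Big(\int(1-\chi)|\D_+\phi|^2-\|\zeta\|^2\Big)+\mathrm{Err},
\]
where
\[
|\mathrm{Err}|\leq C\epsilon|t|\int_\cN\Big(|\D_x\phi|^2+\frac{|\xi|^2}{t^2}|\phi|^2\Big)+O\big(|t|\|\phi\|_{L^2(\cN)}\|\D_+\phi\|\big).
\]
By \eqref{eq:neck} and \eqref{eq:ext}, $|\mathrm{Err}|\leq C\epsilon|t|^{3/2}+O(t^2)$. The integral on the right-hand side of \eqref{eq:excess} is at most $\cI\leq|t|^{1/2}$. Therefore,
\begin{equation}\label{eq:dK}
\Big|\frac d{dt}(t^2\cK)\Big|\leq(2+C\epsilon)|t|^{3/2}+O(t^2).
\end{equation}

\subsection{Closing the bootstrap}\label{sub:close}

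By \eqref{eq:init} and \eqref{eq:IK}, $t_n^2\cK(t_n)=O(|t_n|^3)$. We integrate \eqref{eq:dK} from $t$ to $t_n$, divide by $t^2$, and use \eqref{eq:IK} again. The result is
\[
\cI(t)\leq\Big(\frac45+C\epsilon\Big)|t|^{1/2}+O(|t|).
\]
As $C$ is absolute, we can fix $\epsilon$ at the outset so that $C\epsilon\leq\frac1{20}$. This determines $r$, $\chi$, and the implicit constants. Taking $|t_0|$ small, we conclude that $\cI(t)\leq\frac9{10}|t|^{1/2}$. This proves Lemma \ref{lem:boot}, and hence Theorem \ref{thm:exist}.\qed

\end{document}
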